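\documentclass[letterpaper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\LL}{\mathcal L}
\newcommand{\JJ}{\mathcal J}
\newcommand{\TT}{\mathcal T}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\e}{{\rm e}}
\renewcommand{\d}{{\rm d}}

\begin{document}
\title{Optimal major arcs approximations and the phase changes of divisor sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the least mean square error with which $\tau_k(n)$, $n\le x$, can be approximated by a major arcs approximation of level $x^{1-1/c}$, for every real $k>0$ and every $c>1$. It is given by the random matrix function $\gamma_k(c)$ of Keating, Rodgers, Roditty-Gershon and Rudnick, with all of its phase changes. For integral $k$ it is also the least variance in progressions to almost all large moduli. We deduce that the Keating--Snaith constant is, for every real $k>0$, the value of an extremal problem on the integers. These results are unconditional. They come from an analogue over $\mathbb Z$ of Rodgers's decomposition of arithmetical functions on $\mathbb F_q[T]$.
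\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be an arithmetical function and let $F$ be a simpler function intended to model it. The quality of the model in progressions modulo $q$ is measured by the variance
\[
V(f-F;x,q):=\sum_{1\le a\le q}\Big|\sum_{\substack{n\le x\\ n\equiv a\bmod q}}\big(f(n)-F(n)\big)\Big|^2 .
\]
Taking for $F$ the best function of $(n,q)$ gives the probabilistic variance. For $f=\tau_k$ and $x=q^{c+o(1)}$, the work of Keating, Rodgers, Roditty-Gershon and Rudnick \cite{KRRR} predicts that the reduced classes then contribute an arithmetical factor times $\gamma_k(c)x(\log q)^{k^2-1}$, where
\begin{equation}\label{gammaint}
\gamma_k(c)=\frac1{k!\,G(k+1)^2}\int_{[0,1]^k}\delta(w_1+\dots+w_k-c)\prod_{i<j}(w_i-w_j)^2\,\d w
\end{equation}
and $G$ is the Barnes function. This is a different polynomial on each of $[0,1],\dots,[k-1,k]$, and its integral is the constant in the moment conjecture of Keating and Snaith \cite{KS}. Rodgers and Soundararajan \cite{RS} proved a smoothed and averaged form of the prediction for $c<1+2/k$, and deduced it from GRH for $c<2$. The other end of the range is reached through the functional equation, as in \cite{Le}. The intermediate phase changes appear over function fields and in the heuristics of Conrey and Keating \cite{CK}. To our knowledge they have not appeared in any theorem about $\tau_k$ over the integers.

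Following Vaughan \cite{Va} and Browning and Heath-Brown \cite{BHB}, La Bret\`eche and Fiorilli \cite{BF} chose for $F$ the contribution $F_R$ of the major arcs, a combination of the Ramanujan sums $c_r(n)$ with $r\le R$. For $R\le x^{\eta/k}$ they evaluated the resulting variance on average over large moduli and found $\gamma_k(c)$ again, now with $R=x^{1-1/c}$. This raises two questions. Can another approximation of the same level do better? And what happens for $R>\sqrt x$, that is for $c>2$, where the Ramanujan sums cease to be nearly orthogonal on $[1,x]$? We answer both.

Let $\TT_A(x,R)$ be the set of functions
\[
F(n)=\sum_{\substack{d\mid n\\ d\le R}}\xi_d(n)\quad(n\le x),\qquad\text{with}\quad \|\xi_d\|_{\BV}\le(\tau(d)\log x)^A .
\]
Here $\xi_d:[1,x]\to\mathbb C$, and $\|\cdot\|_{\BV}$ is the supremum norm plus the total variation. No regularity in $d$ is required. For large $A$ this set contains the approximations to $\Lambda$ and $\tau_k$ used in \cite{Va,BF}, and the usual sieve weights of level $R$. We write
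\[
\|f\|_2^2:=\sum_{n\le x}|f(n)|^2,\qquad D_A(f;x,R):=\inf_{F\in\TT_A(x,R)}\|f-F\|_2^2 .
\]
For real $k>0$ let $\tau_k(n)$ be the coefficients of $\zeta(s)^k$. The Selberg--Delange method \cite[Chapter II.5]{Te} gives
\begin{equation}\label{SD}
\|\tau_k\|_2^2\sim C_k\frac{x(\log x)^{k^2-1}}{\Gamma(k^2)},\qquad C_k:=\prod_p\Big(1-\frac1p\Big)^{k^2}\sum_{r\ge0}\frac{\tau_k(p^r)^2}{p^r}.
\end{equation}

\begin{theorem}[Variance of $\tau_k$]\label{thvar}
Fix an integer $k\ge2$ and $c>1$, and let $R=x^{1-1/c}$. There is $\eta=\eta(k,c)>0$ such that, for every sufficiently large fixed $A$, some $F\in\TT_A(x,R)$ satisfies
\[
V(\tau_k-F;x,q)=\big(C_k\gamma_k(c)+o(1)\big)\,x\Big(\log\frac xR\Big)^{k^2-1}
\]
for all $q\le x$ with $O(x^{1-\eta})$ exceptions. For every $F\in\TT_A(x,R)$, the right hand side is a lower bound for the left, again with $O(x^{1-\eta})$ exceptions.
\end{theorem}

To extend $\gamma_k$ to real $k>0$, let $\lambda=(\lambda_1\ge\lambda_2\ge\cdots)$ be a partition with hook lengths $h(i,j)$, and put
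\[
s_\lambda(1^k):=\prod_{(i,j)\in\lambda}\frac{k+j-i}{h(i,j)},\qquad I_k(m,N):=\sum_{\substack{\lambda\vdash m\\ \lambda_1\le N}}s_\lambda(1^k)^2 .
\]
The weights $s_\lambda(1^k)^2\big/\binom{k^2+m-1}{m}$ form a probability measure on the partitions of $m$, the $z$-measure of \cite{KOV}. By \cite[Proposition 1.6]{GR} (the case $k=1$ being trivial), if $m\to\infty$ and $N/m\to\alpha\in(0,1)$, then the measure of $\{\lambda_1\le N\}$ tends to a limit $Z_k(\alpha)$. Since this holds along all such sequences, $Z_k$ is continuous on $(0,1)$. We set $Z_k(\alpha)=1$ for $\alpha\ge1$ and
\begin{equation}\label{gammareal}
\gamma_k(c):=\frac{c^{k^2-1}}{\Gamma(k^2)}Z_k\Big(\frac1c\Big),\qquad\text{so that}\qquad \frac{I_k(m,N)}{N^{k^2-1}}\to\gamma_k(c)\quad\text{as }\frac mN\to c\ne1 .
\end{equation}
For integral $k\ge2$ this agrees with \eqref{gammaint}, by \cite[Theorem 1.5]{KRRR} and \eqref{detk} below.

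\begin{theorem}[Best approximation of $\tau_k$ and $\Lambda$]\label{thdist}
Fix real numbers $k>0$ and $c>1$, and let $R=x^{1-1/c+o(1)}$. For every fixed $A\ge A_0$, where $A_0$ depends only on $k$ and on an upper bound for $c$, we have
\[
D_A(\tau_k;x,R)=\big(C_k\gamma_k(c)+o(1)\big)\,x\Big(\log\frac xR\Big)^{k^2-1},\qquad D_A(\Lambda;x,R)\sim x\log\frac xR .
\]
\end{theorem}

At height $T$, smooth sums $\sum_l l^{-s}$ over $l$ well beyond $T$ are negligible. It is therefore natural to reduce the series $\zeta(s)^k$ modulo multiples of such sums, and to ask how small the diagonal term of its mean square can be made. Define
\[
M_{k,A}(T,X):=\inf_F\sum_{n\le X}\frac{|\tau_k(n)-F(n)|^2}{n},
\]
where $F$ runs over the elements of $\TT_A(X,X)$ with $\xi_d(t)=0$ for $t<dT$.

\begin{theorem}[The Keating--Snaith constant]\label{thKS}
Fix real numbers $k>0$ and $K>1$. For every sufficiently large fixed $A$ we have, as $T\to\infty$,
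\[
M_{k,A}(T,T^K)\sim C_k(\log T)^{k^2}\int_0^K\gamma_k(c)\,\d c .
\]
Moreover
\[
\int_0^\infty\gamma_k(c)\,\d c=\frac{G(1+k)^2}{G(1+2k)} .
\]
\end{theorem}

\begin{remark}
\
\begin{enumerate}
\item Letting $K\to\infty$, or taking $K\ge k$ if $k$ is an integer, we obtain exactly the conjectured asymptotic value of $T^{-1}\int_0^T|\zeta(\frac12+it)|^{2k}\d t$. The definition of $M_{k,A}$ involves neither matrices nor zeros, and $k$ need not be an integer.

\item Theorem \ref{thdist} extends the leading term of \cite[Theorem 6.1]{BF} from $R\le x^{\eta/k}$ to all $R\le x^{1-\varepsilon}$, and shows that $F_R$ is asymptotically optimal in the former range. Together with the positivity of $Z_k$ \cite[Theorem 1.7]{GR}, it shows that $D_A(\tau_k;x,R)=o(\|\tau_k\|_2^2)$ if and only if $k$ is an integer and $c\ge k$.

\item We do not prove the conjectures of \cite{KRRR} or \cite{KS}. The first would require Theorem \ref{thvar} for $q$ as small as $x/R$. We compute the diagonal term in the whole range, but we show that the off-diagonal terms are negligible only for almost all $q>x^{1-\eta}$.
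\end{enumerate}
\end{remark}

Behind these results is a statement about general sequences. Over $\mathbb F_q[T]$ with $q\to\infty$, Rodgers \cite[Theorem 3.1, Corollary 3.5]{Ro} split any function of the factorization type into a truncated divisor sum and an orthogonal remainder, by expanding it in characters of the symmetric group. He asked whether this decomposition extends to the integers in a way consistent with the conjectures. We show that it does.

Let $P_1(n)\ge P_2(n)\ge\cdots$ be the prime factors of $n$, followed by ones. Let $\nu_1(\sigma)\ge\nu_2(\sigma)\ge\cdots$ be the lengths of the $\ell(\sigma)$ cycles of a permutation $\sigma$, followed by zeros. Given $k>0$ and a continuous function $\Phi:[0,1]^r\to\mathbb C$, put $f_\Phi(1)=0$ and
\begin{align*}
f_\Phi(n)&:=\tau_k(n)\,\Phi\Big(\frac{\log P_1(n)}{\log n},\dots,\frac{\log P_r(n)}{\log n}\Big)&&(n\ge2),\\
a_\Phi(\sigma)&:=k^{\ell(\sigma)}\,\Phi\Big(\frac{\nu_1(\sigma)}m,\dots,\frac{\nu_r(\sigma)}m\Big)&&(\sigma\in\mathfrak S_m).
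\end{align*}
Expand $a_\Phi=\sum_{\lambda\vdash m}\widehat a_\Phi(\lambda)\chi^\lambda$ in irreducible characters, and set
\[
\mathcal E_m(t):=\binom{k^2+m-1}{m}^{-1}\sum_{\lambda_1\le tm}|\widehat a_\Phi(\lambda)|^2 .
\]

\begin{theorem}\label{thgen}
Fix $k$, $\Phi$, $0<\alpha<1$ and $\varepsilon>0$, and let $m=\lfloor(\log\log x)^2\rfloor$. For every fixed $A\ge A_0$, where $A_0$ depends only on $k$ and on a lower bound for $\alpha$, we have
\[
\mathcal E_m(\alpha-\varepsilon)-o(1)\le\frac{D_A(f_\Phi;x,x^{1-\alpha})}{\|\tau_k\|_2^2}\le\mathcal E_m(\alpha+\varepsilon)+o(1).
\]
\end{theorem}

\begin{remark}
\
\begin{enumerate}
\item The usual analogy between integers and permutations is too imprecise here, because the remainder must be orthogonal to arbitrary coefficients $\xi_d$ to within every power of $\log x$. We use instead an exact ring homomorphism from symmetric functions to arithmetical functions. Schur functions with a long first row become truncated divisor sums (Section \ref{secapprox}). Those with a short first row become almost orthogonal to all such sums (Section \ref{secfirst}). Suitably normalized, the map is asymptotically a contraction (Section \ref{secmean}). The only input on zeros is the classical zero-free region.

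\item Several tools are borrowed. The image of the homomorphism is generated by the functions $\mu*\log^j$ of Bombieri's asymptotic sieve \cite{Bo}, and biased sequences with a prescribed level of distribution were built in another way by Ford \cite{Fo}. The operator in Lemma \ref{lemsym} is the particle counting operator of the infinite wedge \cite{Ok}. Our use of the dual Cauchy identity follows Bump and Gamburd \cite{BG}, and the sampling in the proof of Theorem \ref{thgen} is Kingman's \cite{Ki}. The link between $z$-measures and divisor functions was found, over $\mathbb F_q[T]$, by Gorodetsky and Rodgers \cite{GR}.
\end{enumerate}
\end{remark}

\section{Major arcs approximation of arbitrary level}\label{secapprox}

In this section we construct the approximation. Until the end of Section \ref{secmean} we fix $k\ge0$, $0<\alpha<1$ and $0<\varepsilon<\min(\alpha/2,1-\alpha)$, with $\tau_0$ the unit for convolution. We take $x$ large and put
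\[
\LL:=\log x,\qquad m:=\lfloor(\log\LL)^2\rfloor,\qquad R:=x^{1-\alpha},\qquad N_\pm:=\lfloor(\alpha\pm\varepsilon)m\rfloor .
\]
Thus $\LL=\e^{o(m)}$ and $m=\LL^{o(1)}$. Implied constants may depend on all fixed parameters.

We use the standard facts and notation of \cite[Chapter I]{Ma}. Let $\Sym=\bigoplus_j\Sym_j$ be the ring of symmetric functions over $\mathbb C$, which is freely generated by the power sums $p_j$. An element $b\in\Sym_j$ is identified with a class function on $\mathfrak S_j$ by writing $b=\sum_{\nu\vdash j}b(\nu)p_\nu/z_\nu$, and $\|b\|^2:=\sum_\nu|b(\nu)|^2/z_\nu$. The Schur functions $s_\lambda$ correspond to the $\chi^\lambda$ and form an orthonormal basis. We have
\[
H(t):=\sum_{j\ge0}h_jt^j=\exp\Big(\sum_{j\ge1}\frac{p_jt^j}j\Big)=\Big(\sum_{j\ge0}e_j(-t)^j\Big)^{-1},\qquad h_j(\nu)=1,\quad e_j(\nu)=\pm1 .
\]
For $y>0$ define $h_j^{(y)}$ by $H(t)^y=\sum_jh_j^{(y)}t^j$. Then
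\begin{equation}\label{hy}
h_j^{(y)}(\nu)=y^{\ell(\nu)},\qquad h_j^{(y)}=\sum_{\lambda\vdash j}s_\lambda(1^y)s_\lambda,\qquad\sum_{\nu\vdash j}\frac{y^{\ell(\nu)}}{z_\nu}=\binom{y+j-1}j .
\end{equation}
Let $\Pi_N$ be the orthogonal projection onto the span of the $s_\lambda$ with $\lambda_1\le N$. For an integer $B\ge1$, we call a homogeneous $b$ of degree at most $m$ \emph{$B$-bounded} if $|b(\nu)|\le m^BB^{\ell(\nu)}$ for all $\nu$.

\begin{lemma}\label{lemsym}
Let $a\in\Sym_m$ be $B$-bounded and let $N\ge\alpha m/3$. Then
\[
a=\Pi_Na+\sum_{N<j\le m}h_jb_j\qquad(b_j\in\Sym_{m-j}),
\]
where $\Pi_Na$ and the $b_j$ are $B'$-bounded, with $B'$ depending only on $B$ and on a lower bound for $\alpha$.
\end{lemma}

\begin{proof}
Let $b^\perp$ denote the adjoint of multiplication by $b$. For $j\ge1$ consider Bernstein's operator $\mathbf B_j=\sum_{i\ge0}(-1)^ih_{j+i}e_i^\perp$ \cite[I.5, Example 29]{Ma}. It sends $s_\rho$ to the Jacobi--Trudi determinant attached to the sequence $(j,\rho_1,\rho_2,\dots)$. This determinant vanishes if $j=\rho_i-i$ for some $i$. Otherwise it equals $\pm s_\lambda$, where
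\[
\{\lambda_i-i+1:i\ge1\}=\{j\}\cup\{\rho_i-i:i\ge1\}.
\]
Every $\lambda$ for which the left hand set contains $j$ arises from exactly one $\rho$. Hence $\mathbf B_j\mathbf B_j^*$ is the orthogonal projection onto the span of these $s_\lambda$, and
\[
\mathbf N:=\sum_{N<j\le m}\mathbf B_j\mathbf B_j^*\qquad\text{satisfies}\qquad\mathbf Ns_\lambda=\#\{i:\lambda_i-i+1>N\}\,s_\lambda\quad(\lambda\vdash m).
\]
These eigenvalues are integers in $[0,3/\alpha]$, and they vanish exactly when $\lambda_1\le N$. Therefore
\[
\Pi_Na=\prod_{1\le r\le3/\alpha}\Big(1-\frac{\mathbf N}r\Big)a=a-\mathbf Na',
\]
where $a'$ is a fixed polynomial in $\mathbf N$ applied to $a$. Every term of $\mathbf Na'$ has a factor $h_{j+i}$ with $j+i>N$, which gives the decomposition.

For the bounds, we use the formulas
\[
(bb')(\nu)=\sum_{S\subset\{1,\dots,\ell(\nu)\}}b(\nu_S)b'(\nu_{S^c}),\qquad(b^\perp b')(\nu)=\sum_\rho\frac{\overline{b(\rho)}\,b'(\nu\cup\rho)}{z_\rho},
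\]
where $\nu_S$ consists of the parts indexed by $S$. With \eqref{hy}, they show that in degrees at most $m$ each of $h_j,e_j,h_j^\perp,e_j^\perp$ sends $B$-bounded elements to $3B$-bounded ones. It remains to note that $\mathbf N$ is a signed sum of at most $(m+1)^3$ products of four such operators.
\end{proof}

Let $\iota$ be the homomorphism from $\Sym$ to the ring of arithmetical functions under Dirichlet convolution such that
\[
(\iota p_j)(n):=\Lambda(n)\frac{(\log n)^{j-1}}{(j-1)!}.
\]
It sends $\sum_jp_jt^j/j$ to the function with Dirichlet series $\log\zeta(s-t)-\log\zeta(s)$. Thus, as power series in $t$,
\begin{equation}\label{Hzeta}
H(t)\longmapsto\frac{\zeta(s-t)}{\zeta(s)} .
\end{equation}
Raising this to the power $y$ gives
\begin{equation}\label{star}
\tau_y*\iota h_j^{(y)}=\tau_y\frac{\log^j}{j!},\qquad\text{and in particular}\qquad\iota h_j=\mu*\frac{\log^j}{j!}.
\end{equation}
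Since $\iota p_\nu\ge0$, it follows that for $B$-bounded $b\in\Sym_j$ and $|g|\le\tau_B$ we have
\begin{equation}\label{pointwise}
|(g*\iota b)(n)|\le m^B\tau_B(n)\frac{(\log n)^j}{j!}.
\end{equation}
For $b\in\Sym_m$ we define
\[
\JJ b:=\frac{m!}{\LL^m}\,\tau_k*\iota b .
\]
For instance $\JJ h_m^{(k)}(n)=\tau_k(n)(\log n/\LL)^m$ when $k>0$, which is close to $\tau_k(n)$ for most $n\le x$.

\begin{proposition}\label{propI}
Let $a\in\Sym_m$ be $B$-bounded. There is $F\in\TT_{A_0}(x,R)$ such that
\[
\|\JJ(a-\Pi_{N_+}a)-F\|_2^2\ll x\LL^{-10}.
\]
Here $A_0$ depends only on $k$, $B$ and a lower bound for $\alpha$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lemsym} with $N=N_+$, enlarging $B'$ so that $B'\ge k+1$. By \eqref{star},
\[
\JJ(a-\Pi_Na)(n)=\sum_{d\mid n}\xi_d(n),\qquad\xi_d(t):=\frac{m!}{\LL^m}\sum_{N<j\le m}(\tau_k*\mu*\iota b_j)(d)\,\frac{(\log^+(t/d))^j}{j!}.
\]
Write $x/d=x^\sigma$. As $|\tau_k*\mu|\le\tau_{B'}$, the bound \eqref{pointwise} gives
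\[
\|\xi_d\|_{\BV}\le2m^{B'}\tau_{B'}(d)\sum_{j>(\alpha+\varepsilon)m}\binom mj\sigma^j(1-\sigma)^{m-j}.
\]
The last sum is at most $1$ and $\tau_{B'}\le\tau^{B'}$, so the terms with $d\le R$ form an element $F$ of $\TT_{B'+1}(x,R)$. If $d>R$, then $\sigma<\alpha$ and the sum is at most $\e^{-2\varepsilon^2m}$ by Hoeffding's inequality. These terms contribute $O(m^{B'}\e^{-2\varepsilon^2m}\tau_{B'+1}(n))$, which is acceptable because $\LL=\e^{o(m)}$.
\end{proof}

\section{First moment on multiples}\label{secfirst}

We now show that the other part of the decomposition has very small sums over the multiples of $d\le R$. We write $\langle f,g\rangle:=\sum_{n\le x}f(n)\overline{g(n)}$.

\begin{proposition}\label{propdual}
Fix $A$ and $B$. Let $v\in\Sym_m$ be $B$-bounded with $\Pi_{N_-}v=v$. Then, uniformly for $F\in\TT_A(x,R)$,
\[
\langle\JJ v,F\rangle\ll x\LL^{-10}.
\]
\end{proposition}

The idea is to write $\JJ v$ as an average of multiplicative functions over the unitary group. Put $N:=N_-$ and $\kappa:=m/\LL$, so that $x^\kappa=\e^m$. For $U\in{\rm U}(N)$ with eigenvalues $u_1,\dots,u_N$, define $g_U$ by
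\[
\mathcal G_U(s):=\sum_{n\ge1}\frac{g_U(n)}{n^s}=\zeta(s)^k\prod_{i=1}^N\frac{\zeta(s)}{\zeta(s-\kappa u_i)} .
\]
Then $|g_U(n)|\le\tau_{3m}(n)n^\kappa$. We recall the dual Cauchy identity
\begin{equation}\label{cauchy}
\prod_{i=1}^NH(y_i)^{-1}=\sum_{\lambda_1\le N}(-1)^{|\lambda|}s_{\lambda'}(y_1,\dots,y_N)\,s_\lambda ,
\end{equation}
and that the functions $s_{\lambda'}(U)$ with $\lambda_1\le N$ are orthonormal for the Haar probability measure. By \eqref{Hzeta} and \eqref{cauchy},
\[
g_U(n)=\sum_{\lambda_1\le N}(-\kappa)^{|\lambda|}s_{\lambda'}(U)\,(\tau_k*\iota s_\lambda)(n).
\]
Grouped by $|\lambda|$, this is the Taylor series of an entire function of $\kappa$, and it converges uniformly in $U$. Writing $v=\sum v_\lambda s_\lambda$ and $\varphi(U):=\sum v_\lambda\overline{s_{\lambda'}(U)}$, we obtain
\begin{equation}\label{unitary}
\JJ v=\frac{(-1)^mm!}{m^m}\int_{{\rm U}(N)}\varphi(U)g_U\,\d U,\qquad\int_{{\rm U}(N)}|\varphi(U)|^2\,\d U=\|v\|^2\le m^{O(1)} .
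\end{equation}

\begin{lemma}\label{lemG}
Let $T:=\exp(m^3)$, and suppose that $\Omega(d)\le m^{2/3}$. The series $\sum_ng_U(dn)n^{-s}$ continues holomorphically to the rectangle $1+\kappa/2\le\Re s\le1+2\kappa$, $|\Im s|\le T$. There its modulus is at most
\[
\e^{o(m)}d^\kappa\,\Big|\det\Big(1-\frac\kappa{s-1}U\Big)\Big|,
\]
uniformly in $d$ and $U$.
\end{lemma}

\begin{proof}
We have $N\kappa\log T\le m^5/\LL=o(1)$. By the classical zero-free region \cite[Theorem 6.7]{MV}, the logarithmic derivative of $(w-1)\zeta(w)$ is holomorphic and $O(\log T)$ for $\Re w\ge1-\kappa$, $|\Im w|\le T+1$. Hence
\[
\frac{\zeta(s)}{\zeta(s-\kappa u_i)}=\Big(1-\frac{\kappa u_i}{s-1}\Big)\exp\big(O(\kappa\log T)\big).
\]
Since $|\zeta(s)|\le\LL$ in the rectangle, this settles the case $d=1$.

In general the series equals $\mathcal G_U(s)\prod_{p^r\|d}E_p$, where, with $X=p^{-s}$,
\[
E_p:=\frac1{L_p}\sum_{i\ge0}g_U(p^{r+i})X^i,\qquad L_p:=\sum_{i\ge0}g_U(p^i)X^i=(1-X)^{-k}\prod_{i=1}^N\frac{1-p^{\kappa u_i}X}{1-X}.
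\]
Each factor of the last product is $1+O(\kappa p^{\kappa-1}\log p)=1+O(\kappa)$, so $|L_p|\asymp1$. We also have $|g_U(p^i)|\le(3mp^\kappa)^i$. If $p>m^2$, summing a geometric series gives $E_p\ll(3mp^\kappa)^r$. If $p\le m^2$, we write the numerator of $E_p$ as $X^{-r}\big(L_p-\sum_{i<r}g_U(p^i)X^i\big)$ and obtain $E_p\ll m^{O(r)}$. Therefore $\prod_{p\mid d}|E_p|\le d^\kappa m^{O(\Omega(d))}=d^\kappa\e^{o(m)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propdual}]
We may assume $B\ge k$. By partial summation it suffices to bound
\[
\sum_{d\le R}(\tau(d)\LL)^A\max_{1\le y\le x/d}\Big|\sum_{n\le y}\JJ v(dn)\Big| .
\]
By \eqref{pointwise} we have $|\JJ v(n)|\le m^B\tau_B(n)$ for $n\le x$. The $d$ with $\Omega(d)>m^{2/3}$ thus contribute at most
\[
x\LL^{O(1)}\sum_{d\le x}\frac{\tau(d)^{A+B}}d\Big(\frac32\Big)^{\Omega(d)-m^{2/3}}\ll x\LL^{O(1)}\Big(\frac23\Big)^{m^{2/3}}\ll x\LL^{-10}.
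\]
For the other $d$, put $Y:=x/d\ge x^\alpha$. It is enough to show that
\begin{equation}\label{goal}
\sum_{n\le y}\JJ v(dn)\ll Y\e^{-\varepsilon^2m/5}\qquad(1\le y\le Y).
\end{equation}

We apply the effective Perron formula \cite[Chapter II.2]{Te} to $\sum_{n\le y}g_U(dn)$, on the line $\Re s=1+2\kappa$ and with height $T=\exp(m^3)$. Its error term is
\[
\ll\e^{O(m)}\sum_{n\ge1}\frac{\tau_{3m}(n)n^\kappa(y/n)^{1+2\kappa}}{1+T|\log(y/n)|}.
\]
The $n$ with $|\log(y/n)|>T^{-1/2}$ contribute at most $\e^{O(m)}YT^{-1/2}\zeta(1+\kappa)^{3m}$. There are $O(YT^{-1/2})$ other $n$. By the Cauchy--Schwarz inequality and $\tau_{3m}^2\le\tau_{9m^2}$, they contribute at most $YT^{-1/4}\LL^{O(m^2)}$. Both quantities are $O(Y\e^{-m})$.

Next we move the contour to $\Re s=1+\beta\kappa$, where $\beta:=1-\varepsilon/2$. By Lemma \ref{lemG}, the horizontal segments contribute $O(Y\e^{O(m)}/T)$. On the new line $w:=\kappa/(s-1)$ satisfies $|w|\le1/\beta$, so orthonormality gives
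\[
\int_{{\rm U}(N)}|\det(1-wU)|^2\,\d U=\sum_{0\le j\le N}|w|^{2j}\le(N+1)\beta^{-2N}.
\]
We insert this in \eqref{unitary} using the Cauchy--Schwarz inequality. As $m!/m^m\ll\sqrt m\,x^{-\kappa}$, we find
\[
\sum_{n\le y}\JJ v(dn)\ll\e^{o(m)}x^{-\kappa}d^\kappa\beta^{-N}Y^{1+\beta\kappa}+Y\e^{-m}
=\e^{o(m)}\beta^{-N}Y^{1-\varepsilon\kappa/2}+Y\e^{-m}.
\]
Finally $Y^\kappa\ge\e^{\alpha m}$, $N\le(\alpha-\varepsilon)m$ and $\log(1/\beta)\le\varepsilon/2+\varepsilon^2/4$. Hence $\beta^{-N}Y^{-\varepsilon\kappa/2}\le\e^{-\varepsilon^2m/4}$, and \eqref{goal} follows.
\end{proof}

\section{Mean square}\label{secmean}

In this section we compare the two norms and prove Theorem \ref{thgen}. Put
\[
\varrho:=\binom{k^2+m-1}{m}^{-1}\|\tau_k\|_2^2\quad\text{if }k>0,\qquad\qquad\varrho:=\frac{mx}\LL\quad\text{if }k=0 .
\]

\begin{proposition}\label{propnorm}
Uniformly for $b\in\Sym_m$, we have $\|\JJ b\|_2^2\le(1+o(1))\varrho\,\|b\|^2$.
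\end{proposition}

We will use the following inequality. Let $t,E_1,E_2\ge0$, $i>0$ and $j\ge1$. If a positive measure $\omega$ on $[0,t]$ satisfies $\omega([0,u])\le(u+E_1)^i/\Gamma(i+1)$ for $0\le u\le t$, then
\begin{equation}\label{beta}
\int_{[0,t]}\frac{(t-u+E_2)^j}{\Gamma(j+1)}\,\d\omega(u)\le\int_{-E_1}^{t+E_2}\frac{(t+E_2-u)^{j-1}(u+E_1)^i}{\Gamma(j)\Gamma(i+1)}\,\d u=\frac{(t+E_1+E_2)^{i+j}}{\Gamma(i+j+1)},
\end{equation}
by integration by parts and the beta integral.

\begin{lemma}\label{lemS}
Let $k>0$ and $E:=\sqrt\LL$. For every partition $\nu$ with $|\nu|\ge2$, every integer $r\ge1$ and $1\le y\le x/r$, we have
\[
S_\nu(r,y):=\sum_{n\le y}\frac{\tau_k(rn)}{\tau_k(r)}\,\iota p_\nu(n)\le k^{\ell(\nu)}\,y\,\frac{(\log y+\ell(\nu)E)^{|\nu|-1}}{(|\nu|-1)!}.
\]
\end{lemma}

\begin{proof}
Put $\Lambda_r(n):=\Lambda(n)\tau_k(rn)/\tau_k(r)$. This equals $k\log p$ at primes $p\nmid r$, and is always at most $\Lambda(n)\tau_{\max(k,1)}(n)$. We have $\sum_{p\mid r}(\log p)/p\ll\log\LL$ and $\sum_{p\mid r,\,p\le y}\log p\ll\min(y,\LL)$. The prime number theorem and Mertens's estimate therefore give, uniformly,
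\begin{equation}\label{pnt}
\sum_{n\le y}\Lambda_r(n)\le ky\Big(1+O\Big(\frac{\log\LL}{\log2y}\Big)\Big),\qquad\sum_{n\le y}\frac{\Lambda_r(n)}n=k\log y+O(\log\LL).
\end{equation}
The first bound proves the lemma for $\nu=(i)$ with $i\ge2$. Adding a part $j$ gives
\begin{equation}\label{rec}
S_{\nu\cup(j)}(r,y)=\sum_{n\le y}\Lambda_r(n)\frac{(\log n)^{j-1}}{(j-1)!}\,S_\nu(rn,y/n).
\end{equation}
In particular, by \eqref{pnt} and a dyadic decomposition,
\[
S_{(1,1)}(r,y)\le ky\sum_{n\le y}\frac{\Lambda_r(n)}n\Big(1+O\Big(\frac{\log\LL}{\log(2y/n)}\Big)\Big)\le k^2y\big(\log y+O((\log\LL)^3)\big),
\]
which proves the lemma for $\nu=(1,1)$. Every other $\nu$ is obtained from one of these cases by adding parts. Partial summation in \eqref{pnt} gives, uniformly for $j\ge1$,
\[
\sum_{n\le y}\frac{\Lambda_r(n)(\log n)^{j-1}}{n\,(j-1)!}=k\frac{(\log y)^j}{j!}+O\Big(\log\LL\,\frac{(\log y)^{j-1}}{(j-1)!}\Big)\le k\frac{(\log y+E)^j}{j!}.
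\]
The inductive step now follows from \eqref{rec} and \eqref{beta}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propnorm}]
Suppose first that $k>0$. We have $\JJ p_\nu\ge0$, and \eqref{star} gives $\sum_{\nu\vdash m}k^{\ell(\nu)}\JJ p_\nu(n)/z_\nu\le\tau_k(n)$ for $n\le x$. By the Cauchy--Schwarz inequality,
\[
\|\JJ b\|_2^2\le\sum_{\nu\vdash m}\frac{|b(\nu)|^2}{k^{\ell(\nu)}z_\nu}\sum_{n\le x}\tau_k(n)\JJ p_\nu(n)
=\frac{m!}{\LL^m}\sum_{\nu\vdash m}\frac{|b(\nu)|^2}{k^{\ell(\nu)}z_\nu}\sum_{r\le x}\tau_k(r)^2S_\nu(r,x/r).
\]
Extending the range to $r\le y\e^E$ and using \eqref{SD}, we have uniformly for $y\ge1$
\[
\sum_{r\le y}\frac{\tau_k(r)^2}r\le(1+o(1))C_k\frac{(\log y+E)^{k^2}}{\Gamma(k^2+1)}.
\]
Lemma \ref{lemS} and \eqref{beta} then give
\[
\|\JJ b\|_2^2\le(1+o(1))\,\|b\|^2\,\frac{m!}{\LL^m}\,C_kx\,\frac{(\LL+(m+1)E)^{k^2+m-1}}{\Gamma(k^2+m)}.
\]
This is the required bound, since $m^2E=o(\LL)$.

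If $k=0$, then $\sum_\nu\JJ p_\nu(n)/z_\nu\le m!\,\LL^{-m}(1*\iota h_m)(n)\le1$ for $n\le x$. Hence $|\JJ b|^2\le\sum_\nu|b(\nu)|^2\JJ p_\nu/z_\nu$ in this range. Lemma \ref{lemS} with $k=r=1$ gives $\sum_{n\le x}\JJ p_\nu(n)\le(1+o(1))mx/\LL$, which completes the proof.
\end{proof}

\begin{proposition}\label{proptransfer}
Fix $B$ and $A\ge A_0$, with $A_0$ as in Proposition \ref{propI}. Let $a\in\Sym_m$ be $B$-bounded, let $W\ge x/\LL^2$, and suppose that
\[
\|f\|_2^2\ll W,\qquad\|f-\JJ a\|_2^2=o(W),\qquad\|f\|_2^2\ge\varrho\|a\|^2-o(W).
\]
Then
\[
\varrho\|\Pi_{N_-}a\|^2-o(W)\le D_A(f;x,R)\le\varrho\|\Pi_{N_+}a\|^2+o(W).
\]
\end{proposition}

\begin{proof}
Note that $\varrho\|a\|^2\ll W$. With $F$ as in Proposition \ref{propI} we have $\|f-F\|_2\le\|\JJ\Pi_{N_+}a\|_2+o(W^{1/2})$. The upper bound follows from Proposition \ref{propnorm}.

For the lower bound let $v:=\Pi_{N_-}a$, which is $B'$-bounded by Lemma \ref{lemsym}. For any $F\in\TT_A(x,R)$, Proposition \ref{propdual} gives
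\[
\|f-F\|_2^2\ge2\Re\langle f-F,\JJ v\rangle-\|\JJ v\|_2^2=\|f\|_2^2-\|f-\JJ v\|_2^2+o(W).
\]
By Proposition \ref{propnorm} we have $\|f-\JJ v\|_2^2\le\varrho\|a-v\|^2+o(W)$. We conclude using $\|a\|^2-\|a-v\|^2=\|v\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thgen}]
We may assume that $\varepsilon$ is small and, increasing $A_0$ by one, that $|\Phi|\le1$. Then $a_\Phi$ is $\lceil k\rceil$-bounded. We check the hypotheses of Proposition \ref{proptransfer} with $W=\|\tau_k\|_2^2$. The first is clear.

Let $y_1,y_2,\dots$ be indeterminates and $y_\nu:=\prod_iy_{\nu_i}$. For $n\ge2$ define $\pi_{n,j}(\nu)\ge0$ by
\[
\sum_\nu\frac{k^{\ell(\nu)}}{z_\nu}\,y_\nu\,(\tau_k*\iota p_\nu)(n)=\tau_k(n)\sum_{j\ge0}\frac{(\log n)^j}{j!}\sum_{\nu\vdash j}\pi_{n,j}(\nu)\,y_\nu .
\]
By \eqref{star}, $\pi_{n,j}$ is a probability measure on the partitions of $j$. For a prime $p$ and $j\ge1$, $\pi_{p,j}$ is concentrated on $(j)$. The left hand side is multiplicative in $n$, being the convolution of $\tau_k$ with the exponential of $k\sum_jy_j\iota p_j/j$, a function supported on prime powers. Consequently $\pi_{n,m}$ can be sampled as follows. Throw $m$ balls independently into boxes labelled by the $p^i\|n$, with probabilities $\log p^i/\log n$. The content of a box with $i=1$ forms one part, and the contents of the other boxes are subdivided in some way.

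Call $n\le x$ typical if $n>x\e^{-\sqrt\LL}$ and the squarefull part of $n$ is at most $\e^{\sqrt\LL}$. For typical $n$, the boxes with $i\ge2$ receive $o(m)$ balls on average. The variances of the proportions of balls in the various boxes add up to at most $1/m$. Hence $\max_i|\nu_i/m-\log P_i(n)/\log n|$ tends to $0$ in probability, uniformly for typical $n$. Since
\[
\JJ a_\Phi(n)=\tau_k(n)\Big(\frac{\log n}\LL\Big)^m\sum_{\nu\vdash m}\pi_{n,m}(\nu)\,\Phi\Big(\frac{\nu_1}m,\dots,\frac{\nu_r}m\Big),
\]
we get $\JJ a_\Phi(n)=f_\Phi(n)+o(\tau_k(n))$ for these $n$. There are $O(x\e^{-\sqrt\LL/2})$ other $n\le x$, at which both functions are bounded by $\tau_k(n)$. The second hypothesis follows from the Cauchy--Schwarz inequality.

For the third, apply what we have just proved and Proposition \ref{propnorm} to $\Psi:=(1-|\Phi|^2)^{1/2}$. By \eqref{hy},
\[
W-\|f_\Phi\|_2^2=\|f_\Psi\|_2^2+1\le\varrho\|a_\Psi\|^2+o(W)=W-\varrho\|a_\Phi\|^2+o(W).
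\]
The theorem follows, since $\varrho\|\Pi_{N_\pm}a_\Phi\|^2=W\,\mathcal E_m(\alpha\pm\varepsilon)$.
\end{proof}

\section{Divisor functions and primes}

\begin{proof}[Proof of Theorem \ref{thdist}]
As $D_A$ is monotonic in $R$ and the main terms are continuous in $c$, we may take $R=x^{1-\alpha}$ with $\alpha=1/c$. For $\Phi=1$ we have $a_\Phi=h_m^{(k)}$, so \eqref{hy} gives $\mathcal E_m(\alpha\pm\varepsilon)\to Z_k(\alpha\pm\varepsilon)$. Letting $\varepsilon\to0$ in Theorem \ref{thgen}, we obtain
\[
D_A(\tau_k;x,R)=(Z_k(\alpha)+o(1))\|\tau_k\|_2^2 .
\]
By \eqref{SD} and \eqref{gammareal}, this is the first assertion.

For the second, we apply Proposition \ref{proptransfer} with $k=0$, $a=p_m$, $f=m\Lambda/\LL$ and $W=m^2x/\LL$. Here $a$ is $1$-bounded, $\|a\|^2=m$ and $\JJ a(n)=f(n)(\log n/\LL)^{m-1}$, so the hypotheses follow from the prime number theorem. The Murnaghan--Nakayama rule gives $p_m=\sum_{j=1}^m(-1)^{m-j}s_{(j,1^{m-j})}$, whence $\|\Pi_{N_\pm}p_m\|^2=N_\pm$. Thus $D_A(f;x,R)\sim\alpha W$. It remains to note that
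\[
D_{A+1}(\Lambda;x,R)\le(\LL/m)^2D_A(f;x,R)\le D_A(\Lambda;x,R).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thKS}]
Let $X=T^K$, and let $F$ be admissible in the definition of $M_{k,A}(T,X)$. Then
\[
\sum_{n\le X}\frac{|\tau_k(n)-F(n)|^2}n\ge\int_1^X\sum_{n\le x}|\tau_k(n)-F(n)|^2\,\frac{\d x}{x^2}.
\]
Put $x=T^c$. The restriction of $F$ to $[1,x]$ vanishes if $c<1$, and lies in $\TT_{A+1}(x,x/T)$ if $1<c\le K$. The lower bound for $M_{k,A}$ follows from \eqref{SD}, Theorem \ref{thdist} and Fatou's lemma.

For the upper bound, fix $\delta>0$ and let $x_i:=T(1+\delta)^i$. On $[1,T]$ we take $F=0$, which contributes $(C_k+o(1))(\log T)^{k^2}\int_0^1\gamma_k$. On $(x_{i-1},x_i]$ we take an element of $\TT_{A_0}(x_i,x_{i-1}/T)$ that attains $D_{A_0}(\tau_k;x_i,x_{i-1}/T)$ to within $1$. There are $O_\delta(\log X)$ intervals, so the resulting $F$ is admissible for $A\ge A_0+2$. Moreover
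\[
\sum_{x_{i-1}<n\le x_i}|\tau_k(n)-F(n)|^2\le D_{A_0}\Big(\tau_k;x_i,\frac{x_{i-1}}T\Big)-D_{A_0+1}\Big(\tau_k;x_{i-1},\frac{x_{i-1}}T\Big)+1 .
\]
The right hand side is always $O(x_i(\log T)^{k^2-1})$. If $\log x_i/\log T\to c>1$, Theorem \ref{thdist} shows that it equals $(C_k\gamma_k(c)+o(1))\,\delta x_{i-1}(\log T)^{k^2-1}$. By bounded convergence, the $n>T$ contribute at most
\[
\Big(\frac\delta{\log(1+\delta)}\,C_k\int_1^K\gamma_k(c)\,\d c+o(1)\Big)(\log T)^{k^2}.
\]
Letting $\delta\to0$ proves the first assertion.

We now evaluate the integral, with $m$ and $N$ denoting free variables. Specializing $p_j\mapsto k$ in \eqref{cauchy} gives, for $0\le r<1$,
\begin{equation}\label{detk}
\det(1-rU)^k=\sum_{\lambda_1\le N}(-r)^{|\lambda|}s_\lambda(1^k)s_{\lambda'}(U),\qquad\int_{{\rm U}(N)}|\det(1-rU)|^{2k}\d U=\sum_{m\ge0}I_k(m,N)r^{2m}.
\end{equation}
Let $r\to1$. The formula of Keating and Snaith \cite{KS} for the unitary group yields
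\[
\Sigma_N:=\sum_{m\ge0}I_k(m,N)=\prod_{j=1}^N\frac{\Gamma(j)\Gamma(j+2k)}{\Gamma(j+k)^2}\sim\frac{G(1+k)^2}{G(1+2k)}N^{k^2}.
\]
Since $I_k(m,N)\ll(m+1)^{k^2-1}$, dominated convergence in \eqref{gammareal} shows that the terms with $m\le KN$ contribute $(\int_0^K\gamma_k+o(1))N^{k^2}$.

For the other terms, we use $|1-ru|^2\ge r|1-u|^2$, valid for $|u|=1$. By \eqref{detk} this gives $\sum_mI_k(m,N)(1-r^{2m})\le(1-r^{kN})\Sigma_N$. Dividing by $1-r$ and letting $r\to1$, we get $\sum_m2mI_k(m,N)\le kN\Sigma_N$. The terms with $m>KN$ thus contribute at most $k\Sigma_N/(2K)$. We conclude by letting $N\to\infty$ and then $K\to\infty$.
\end{proof}

\section{Variance of the divisor function}

It remains to pass from the mean square to the variance. We first remove the major arcs of small denominator, and then use Parseval's identity, as is usual for averages of shifted convolutions (see for example \cite{BBMZ}). Let
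\[
V_q(g,g'):=\sum_{\substack{n,n'\le x\\ n\equiv n'\bmod q}}g(n)\overline{g'(n')},\qquad\text{so that}\qquad V_q(g,g)=V(g;x,q).
\]

\begin{lemma}\label{lemvar}
Fix $A$ and $\eta>0$. Let $g\in\TT_A(x,R')$, and suppose that $Q:=x^{2\eta}$ satisfies $Q\le R'\le x/Q^2$. Then $g=F_0+\Delta$, where $F_0\in\TT_{A'}(x,Q)$ for some $A'=A'(A)$, $\langle\Delta,F_0\rangle=o(x)$, and
\[
V_q(\Delta,\Delta)=\|\Delta\|_2^2+o(x),\qquad V_q(\Delta,F_0)=o(x)
\]
for all $q\le x$ with $O(x^{1-\eta})$ exceptions.
\end{lemma}

\begin{proof}
The indicator function of $d\mid n$ is $d^{-1}\sum_{r\mid d}c_r(n)$. Hence
\[
g(n)=\sum_{r\le R'}\omega_r(n)c_r(n),\qquad\omega_r:=\sum_{\substack{d\le R'\\ r\mid d}}\frac{\xi_d}d,\qquad\|\omega_r\|_{\BV}\le\frac{(\tau(r)\log x)^{O(1)}}r .
\]
Let $F_0$ be the sum over $r\le Q$. Opening $c_r(n)=\sum_{d\mid(r,n)}d\mu(r/d)$, we see that $F_0$ has coefficients $d\sum_{l\le Q/d}\mu(l)\omega_{dl}$, so that $F_0\in\TT_{A'}(x,Q)$. For $t\le x$, partial summation gives
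\[
\sum_{n\le t}\Delta(n)\e^{2\pi in\theta}\ll x^{o(1)}\sum_{Q<r\le R'}\frac1r\sum_{\substack{b\bmod r\\(b,r)=1}}\min\Big(x,\frac1{{\rm dist}(\theta+b/r,\mathbb Z)}\Big).
\]
The fractions with $r_0<r\le2r_0$ are at distance at least $(2r_0)^{-2}$ from each other. So the right hand side is $\ll x^{o(1)}(x/Q+R')\ll x^{1+o(1)}/Q$. If $\theta$ is a rational with denominator at most $Q$, each minimum is at most $rQ$, and the bound improves to $x^{o(1)}R'$. By partial summation again, $\langle\Delta,F_0\rangle\ll x^{o(1)}QR'=o(x)$.

Now let $g'$ be $\Delta$ or $F_0$, and put $\mathcal C(j):=\sum_{n-n'=j}\Delta(n)\overline{g'(n')}$, the sum being over $n,n'\le x$. Parseval's identity gives $\sum_j|\mathcal C(j)|^2\ll x^{3+o(1)}/Q^2$. Therefore
\[
\sum_{q\le x}\big|V_q(\Delta,g')-\langle\Delta,g'\rangle\big|\le\sum_{0<|j|<x}\tau(|j|)|\mathcal C(j)|\ll\frac{x^{2+o(1)}}Q .
\]
The summand on the left thus exceeds $xQ^{-1/3}$ for only $O(xQ^{-1/2})$ values of $q$.
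\end{proof}

\begin{proof}[Proof of Theorem \ref{thvar}]
We first observe that $\tau_k\in\TT_k(x,x^{1-1/k})$ for large $x$. In a factorization $n=n_1\cdots n_k$, let $i$ be the first index at which the largest factor occurs, and let $d=n/n_i\le x^{1-1/k}$. Once $i$ and the other factors are fixed, the condition on $n_i$ is a lower bound for $n$. So $\xi_d$ is a sum of $k\tau_{k-1}(d)$ indicator functions of half-lines.

Put $R':=\max(R,x^{1-1/k})$, and define $\eta$ by $x^{2\eta}=\min(R,(x/R')^{1/2})$. Write $W:=x(\log(x/R))^{k^2-1}$. Given $F\in\TT_A(x,R)$, we apply Lemma \ref{lemvar} to $g=\tau_k-F$. Then $\Delta=\tau_k-(F+F_0)$, and $F+F_0\in\TT_{A''}(x,R)$ with $A''$ depending only on $A$ and $k$. Theorem \ref{thdist} gives
\begin{equation}\label{low}
\|\Delta\|_2^2\ge(C_k\gamma_k(c)+o(1))W .
\end{equation}
Outside the exceptional set of moduli we have
\[
V(\tau_k-F;x,q)\ge V_q(\Delta,\Delta)+2\Re V_q(\Delta,F_0)=\|\Delta\|_2^2+o(x),
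\]
which proves the lower bound.

Finally, choose $F\in\TT_{A_0}(x,R)$ attaining $D_{A_0}(\tau_k;x,R)$ to within $1$. Since $\langle\Delta,F_0\rangle=o(x)$, we have $\|\Delta\|_2^2\le\|\tau_k-F\|_2^2+o(x)$. By Theorem \ref{thdist}, \eqref{low} is then an equality. As $V(\tau_k-F-F_0;x,q)=\|\Delta\|_2^2+o(x)$ outside the exceptional set, $F+F_0$ is the required approximation.
\end{proof}

\end{document}
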